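\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmcite}{Theorem}
\renewcommand{\thethmcite}{\Alph{thmcite}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\renewcommand{\H}{\mathbb H}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathbf V}
\newcommand{\B}{\mathbf B}
\newcommand{\kk}{\mathsf k}
\newcommand{\nn}{\mathsf n}
\newcommand{\xx}{\mathsf x}
\newcommand{\yy}{\mathsf y}
\DeclareMathOperator*{\Res}{Res}

\title[Genus expansion of unitary minimal Liouville gravity]{Boundary singular vectors and the genus expansion of unitary minimal Liouville gravity}
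\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute in every genus Polyakov's path integral for Liouville gravity coupled to the unitary minimal model $(m,m+1)$, $m\geq3$, the first case being the Ising model. The Liouville factor is the probabilistic one, and the minimal model enters through its sewing properties. We show that the integrals over moduli space, with or without boundaries, are the invariants of the topological recursion on a Chebyshev curve, as matrix models predict. The proof starts from a boundary singular vector at level two, which gives a conserved current on moduli space. The remainder terms in Stokes' formula for this current form the loop equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Liouville gravity and matrix models}

\subsubsection{Polyakov's path integral}
Polyakov~\cite{Pol} proposed to couple a conformal field theory (CFT) to two-dimensional gravity through integrals over the moduli space of Riemann surfaces of genus $g$,
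\begin{equation}\label{eq:polyakov}
\mc Z_g(\mu)=\int_{\mc M_g}Z^{\rm gh}\,Z^M\,Z^L .
\end{equation}
In this paper an integer $m\geq3$ is fixed and the three factors are as follows.
\begin{itemize}
\item $Z^M$ is the partition function of the diagonal unitary minimal model of central charge $c_M=1-\frac6{m(m+1)}$.
\item $Z^L$ is the Liouville partition function with cosmological constant $\mu>0$ and coupling constant $\gamma=2\sqrt{m/(m+1)}$. Its central charge is $c_L=1+6Q^2=26-c_M$, where $Q=\frac\gamma2+\frac2\gamma$.
\item $Z^{\rm gh}$ is the ghost determinant, viewed as a density on $\mc M_g$.
\end{itemize}
The factor $Z^L$ was constructed from the Gaussian free field in~\cite{DKRV,GRV}; see~\cite{GRW} for surfaces with boundary. Guillarmou, Rhodes and Vargas~\cite{GRV} also proved that~\eqref{eq:polyakov} converges when $Z^M$ is a power, of central charge at most one, of the free boson partition function. They did not compute it.

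\subsubsection{The conjecture and earlier work}
It has been expected since 1990 that the numbers $\mc Z_g$ are the coefficients of the genus expansion of a double-scaled matrix model, governed by the string equation of Douglas~\cite{Dou}. The spectral curve of this model is given by Chebyshev polynomials~\cite{SS}, and its genus expansion is computed by the topological recursion~\cite{EO,BBE}.

In physics the Liouville integrals have been evaluated in low topologies, among them the sphere with four points~\cite{BZ}, the torus with one point~\cite{AB} and the annulus~\cite{KOPSS}. Rigorous results on the annulus are obtained in~\cite{Wu,ARS2}, and a string equation for conformal loop ensembles on the sphere is the subject of~\cite{SWX}. We know of no evaluation of~\eqref{eq:polyakov} for these minimal models when $g\geq2$.

\subsection{Main results}

\subsubsection{The topological recursion}
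Let $\xx,\yy$ be the polynomials defined by
\[
\xx(\cos\vartheta)=\cos m\vartheta,\qquad \yy(\cos\vartheta)=\cos (m+1)\vartheta .
\]
The zeros of $d\xx$ are the points $\cos(a\pi/m)$, $1\leq a<m$. Near each of them let $z\mapsto z^*$ be the local involution that preserves $\xx$. Starting from $\omega_{0,1}=\yy\,d\xx$ and $\omega_{0,2}=dz\,dz'/(z-z')^2$, one sets
\begin{equation}\label{eq:TR}
\omega_{g,n+1}(z_0,J)=\Res_{d\xx(z)=0}\frac{\frac12\int_{z^*}^z\omega_{0,2}(z_0,\cdot)}{\omega_{0,1}(z)-\omega_{0,1}(z^*)}
\Big[\omega_{g-1}(z,z^*,J)+\sideset{}{'}\sum_{\substack{g_1+g_2=g\\ J_1\sqcup J_2=J}}\omega_{g_1}(z,J_1)\,\omega_{g_2}(z^*,J_2)\Big].
\end{equation}
The prime excludes $\omega_{0,1}$, and we omit the number of variables when it is clear. For $g\geq2$ the free energy is $F_g=\frac1{2-2g}\Res_{d\xx=0}\Psi\,\omega_{g,1}$, where $d\Psi=\yy\,d\xx$.

\begin{theorem}\label{thm:closed}
There are constants $C_0,K>0$, independent of $g$, such that for every $g\geq2$ the integral~\eqref{eq:polyakov} converges and
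\[
\mc Z_g(\mu)=C_0\,K^{2-2g}\Big(\frac{\mu}{\sin(\pi\gamma^2/4)}\Big)^{(1-g)(2+\frac1m)}F_g .
\]
\end{theorem}

The constants $C_0$ and $K$ depend on how the determinants and $Z^M$ are normalized, and we do not compute them. The dependence on $\mu$ follows from a shift of the zero mode, so from now on $\mu=\sin(\pi\gamma^2/4)$.

\subsubsection{Surfaces with boundary}
Let the $j$-th boundary circle carry a Cardy boundary condition $a_j\in\{1,\dots,m-1\}$ and a boundary cosmological constant $x_j$, and let $L_j$ be its quantum length. We denote by $W_{g,n}(a_1,x_1;\dots;a_n,x_n)$ the Polyakov integral with an insertion of $L_1\cdots L_n$; see~\eqref{eq:defW}.

For $x\in\C\setminus((-\infty,-1]\cup[1,\infty))$ let $z_k(x)=\cos\vartheta$ be the root of $\xx(z)=x$ with $(k-1)\frac\pi m<\Re\vartheta<k\frac\pi m$. For a one-form $\omega$ put
\[
\omega[a,x]=\frac1{dx}\sum_{k=1}^a\omega\big(z_k(\epsilon_ax)\big),\qquad \epsilon_a=(-1)^{a+1}.
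\]

\begin{theorem}\label{thm:open}
For $n\geq1$, $2g-2+n>0$ and $\Re x_j>0$,
\[
W_{g,n}(a_1,x_1;\dots;a_n,x_n)=K^{2-2g-n}\,\omega_{g,n}[a_1,x_1;\dots;a_n,x_n].
\]
\end{theorem}

We do not construct the minimal model. We use the standard properties (M1)--(M3) recalled in Subsection~\ref{sub:matter}, and both theorems hold for any family of partition functions with these properties.

\subsection{From singular vectors to loop equations}

\subsubsection{The method}
Cercl\'e and Huguenin~\cite{CH}, extending~\cite{Cer}, compute boundary singular vectors of Toda CFT in the following way. The singular vector vanishes at the algebraic level, so only the remainder terms in Stokes' formula are left. These terms sit where points collide, and they converge to other correlation functions. For suitably tuned cosmological constants they cancel. The Liouville case that we need is the following; see also~\cite{BB,BW}.

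\begin{thmcite}[\cite{Cer,Ang}]\label{thm:A}
Let $\V$ be a product of bulk and boundary vertex operators on $\H$ such that $B_{-2/\gamma}(t)\V$ satisfies the Seiberg bounds. Let the boundary cosmological constant have nonnegative real part and jump only at insertions, and let $\mu_L,\mu_R$ be its values on the two sides of $t$. Then, in the weak sense,
\[
\Big(\frac{\gamma^2}4\partial_t^2+\sum_k\frac{\partial_{z_k}}{t-z_k}+\frac{\Delta_k}{(t-z_k)^2}\Big)\ps{B_{-2/\gamma}(t)\V}
=\Big(1-\frac{\gamma^2}4\Big)(\mu_L+\mu_R)\ps{B_{\gamma-2/\gamma}(t)\V}.
\]
The sum runs over the points of $\V$ and the mirror images of the bulk ones. If $\mu_L+\mu_R=0$, the correlation function is smooth.
\end{thmcite}

We apply the idea of~\cite{CH} to the integral over moduli space. Take two points $t,s$ on one boundary circle, with cosmological constants $x$ and $-x$ on the two arcs. At $t$ and $s$ insert the two Liouville fields of Theorem~\ref{thm:A}, each multiplied by a degenerate matter field. The two singular vectors at $t$ then give a conserved current on moduli space. Stokes' formula leaves remainder terms in three places: where $t$ meets $s$, where a strip containing both points is pinched, and where their circle shrinks to a point. Each of these terms converges to Polyakov integrals.

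To state the outcome write $b\sim a$ for $|a-b|=1$, and set
\begin{equation}\label{eq:disk}
d_a=\frac{\sin(a\pi/m)}{\sin(\pi/m)},\qquad w(\cos\theta)=\cos\big((1+\tfrac1m)\theta\big),\qquad W_{0,1}(a,x):=K\,d_a\,w(x).
\end{equation}
Given $g$ and $J=(a_j,x_j)_{1\leq j\leq n}$ with $x_j>0$, define
\begin{align*}
\mc Q_{ab}(x,x')&=W_{g-1}(a,x;b,x';J)+\sum_{g_1+g_2=g,\ J_1\sqcup J_2=J}W_{g_1}(a,x;J_1)\,W_{g_2}(b,x';J_2),\\
\mc T_a(x)&=\mc Q_{aa}(x,x)-\sum_{j:\,a_j=a}\partial_{x_j}\frac{W_g(a,x;J\setminus j)-W_g(J)}{x_j-x}.
\end{align*}
Let $\mc H_-$ be the space of boundary values on $i\R$ of polynomially bounded holomorphic functions on $\{\Re x<0\}$.

\begin{theorem}\label{thm:loop}
There are $K,C_1>0$ such that, whenever $2g-1+n>0$,
\begin{equation}\label{eq:L1}
\mc T_a(x)+\sum_{b\sim a}\mc Q_{ab}(x,-x)\in\mc H_-\qquad(1\leq a<m).
\end{equation}
Moreover, for $n=0$, $g\geq2$ and $x\in i\R$,
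\begin{equation}\label{eq:L2}
\sum_{a=1}^{m-1}\mc Q_{aa}(\epsilon_ax,\epsilon_ax)+\sum_{a=1}^{m-2}\mc Q_{a,a+1}(\epsilon_ax,-\epsilon_ax)=-C_1\,\partial_\mu\mc Z_g .
\end{equation}
\end{theorem}

\subsubsection{Related ideas}
Equations of the form~\eqref{eq:L1} were found by Kostov~\cite{Ko1} for height models on random lattices. Here they are derived from the continuum path integral. In physics the product of the two degenerate fields at $t$ is an element of the ground ring~\cite{Wit,Ko2}. The reduction of moduli integrals to boundary terms goes back to Belavin and Zamolodchikov~\cite{BZ}, and is used in~\cite{AB,CEMR} for moduli spaces of complex dimension one. Lemma~\ref{lem:adjoint} is a form of the Virasoro equivariance of the Mumford isomorphism~\cite{BS}. The use of Loewner flows on moduli space follows~\cite{Dub}, and a related integration by parts appears in~\cite{BJ}. Proposition~\ref{prop:OPE} uses the localization idea of Rhodes and Vargas~\cite{RV}.

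\subsubsection{Scope and perspectives}
Our estimates use that the matter weights are nonnegative, that $c_M<1$, and that $|t-s|^{-2/m}$ is integrable. They do not cover non-unitary minimal models or the $c_M=1$ string, and we do not treat bulk matter insertions.

\section{Background and preliminary reminders}

We use throughout the notation
\[
\eps=Q-\gamma,\quad p=\frac4{\gamma^2}=1+\frac1m,\quad \nn=2\cos\frac\pi m,\quad \beta_*=-\frac2\gamma,\quad \beta=\gamma-\frac2\gamma,\quad \nu=-\frac{\beta_*\beta}2,\quad h=\frac{m+3}{4m}.
\]
These numbers satisfy
\begin{equation}\label{eq:numbers}
c_M=1-6\eps^2,\quad \frac{\beta_*+\beta}2=-\eps,\quad \nu+2h=p,\quad \nu-2h=-\frac2m,\quad h+\frac{\eps^2}4>\frac1{\gamma^2},\quad \sum_{b\sim a}d_b=\nn d_a .
\end{equation}
The letters $\kk,\kk'$ denote positive constants that depend only on $m$ and on our normalizations, and not on the topology. They may change from one statement to the next.

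Surfaces $\Sigma$ are compact and oriented, with a conformal metric that extends smoothly to the double. We write $\mc M_{g,n}$ for the moduli space of surfaces of genus $g$ with $n$ labelled boundary circles. Integrals over it are orbifold integrals.

\subsection{Liouville correlation functions}
Let $X$ be the Neumann Gaussian free field on $\Sigma$, with covariance $-\log{\rm dist}+O(1)$ in the bulk, and let $\Phi=X+\mathbf c$. In terms of circle averages the vertex operators are $V_\alpha=\lim\delta^{\alpha^2/2}e^{\alpha\Phi_\delta}$ in the bulk and $B_\alpha=\lim\delta^{\alpha^2/4}e^{\alpha\Phi_\delta/2}$ on the boundary. The area $A$ and the length $L$ are the chaos measures with densities $V_\gamma$ and $B_\gamma$. For a piecewise constant function $x(\cdot)$ on $\partial\Sigma$ with $\Re x\geq0$ we set
\[
\ps F=\int_\R\E\Big[F(\Phi)\exp\Big(-\frac Q{2\pi}\int_\Sigma \mc K\,\Phi-\mu A(\Sigma)-\int_{\partial\Sigma}x\,dL\Big)\Big]d\mathbf c ,
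\]
where $\mc K$ is the Gauss curvature. Thus $Z^L=Z_X\ps1$ with $Z_X=({\rm Area}/{\det}'\Delta)^{1/2}$.

We say that $V_\alpha$ has \emph{charge} $\alpha$ and that $B_\alpha$ has charge $\alpha/2$. The Seiberg bounds require that all weights be less than $Q$ and that the total charge exceed $Q\chi(\Sigma)$. Under these bounds the correlation functions are finite and continuous in the surface and in the points. They are Weyl covariant, with central charge $6Q^2$ and conformal weights $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$~\cite{GRV,GRW}. We abbreviate
\[
\B=B_{\beta_*}(t)B_\beta(s),\qquad\text{so that}\quad \Delta_{\beta_*}=-1-h,\quad\Delta_\beta=1-h .
\]
We need two exact formulas.

\begin{thmcite}\label{thm:B}
{\rm(i) \cite{ARS1}} Consider the disk with one insertion $V_\gamma$ and zero cosmological constants. The law of $L$ is a multiple of $\ell^{-p}d\ell$. Given $L$, the ratio $A/L^2$ has the inverse gamma law of shape $p-1$ and scale $1/(4\sin\frac{\pi\gamma^2}4)$.

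{\rm(ii) \cite{Wu,ARS2}} On the flat cylinder of circumference $2\pi$ and length $2\pi\tau$, with $x_j=\cos\theta_j>0$,
\[
\ps{L_1L_2}=\frac{\pi\gamma}2\int_\R\frac{\partial_{x_1}\cosh (P\theta_1)\,\partial_{x_2}\cosh (P\theta_2)}{\sinh(\pi P)\sinh(\pi P/p)}\,e^{-\pi\tau P^2/p}\,dP .
\]
\end{thmcite}

The prefactor in (ii) can be checked by letting $\mu\to0$, where $\int_0^\infty x_2\ps{L_1L_2}dx_1=2/\gamma$.

\subsection{The minimal model}\label{sub:matter}
Put $h_j=\frac{((m+1)j-m)^2-1}{4m(m+1)}$, so that $h_1=0$, $h_2=h$ and $h_3=1+\frac2m$. The label $a\in\{1,\dots,m-1\}$ stands for the Cardy boundary condition attached to $h_a$. For $a\sim b$ a boundary field $\psi$ of weight $h$ changes $a$ into $b$. We write $Z^M$ for partition functions. We write $Z^M_{ab}(t,s)$ for the unnormalized correlation function of $\psi(t)\psi(s)$ on a circle whose oriented arc from $s$ to $t$ has label $a$, the other arc having label $b$.

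\begin{itemize}
\item[(M1)] \emph{Covariance.} These functions are smooth, invariant under diffeomorphisms and Weyl covariant with central charge $c_M$. They satisfy the conformal Ward identities, and $(\frac{\gamma^2}4L_{-1}^2-L_{-2})\psi=0$.
\item[(M2)] \emph{Sewing.} Near every nodal pointed surface they are given by the locally uniformly convergent sum over intermediate states. The closed channel has nonnegative weights and a unique vacuum. A strip with labels $a,b$ carries one copy of each irreducible Virasoro module of weight $h_j$, for $j=|a-b|+1,|a-b|+3,\dots,\min(a+b,2m-a-b)-1$.
\item[(M3)] \emph{The disk.} On the disk, $Z^M=\kk\,d_a$. Normalize $\psi$ so that $Z^M_{ab}=d_b\,Z^M\,|t-s|^{-2h}$ on the half-plane, where $Z^M$ has label $a$. Then, when the arc of label $b$ shrinks, the operator product expansion of $\sum_{b\sim a}Z^M_{ab}$ contains only the vacuum module.
\end{itemize}

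The last assertion follows from the boundary structure constants of~\cite{Run}. The consistency of sewing in all genera is the theorem of Fjelstad, Fuchs, Runkel and Schweigert~\cite{FFRS}. For its application to conformal blocks of rational vertex operator algebras, including convergence, see~\cite{Hua,DGT,Gui,DW}.

\subsection{The measure on moduli space}

\subsubsection{Definition}
Let $\mc X$ be the double of $\Sigma$, with $\mc X=\Sigma\sqcup\bar\Sigma$ if $\Sigma$ is closed. Let $e=\eta_1\wedge\dots\wedge\eta_N$ be a nonzero element of the Hodge line $\lambda=\det H^0(\mc X,K_{\mc X})$, so that $N=b_1(\Sigma)$. We attach three quantities to $e$.
\begin{itemize}
\item The Mumford form $\mathfrak m(e)$ is the holomorphic volume form on moduli space that corresponds to $e^{13}$ under Mumford's isomorphism, normalized over $\Z$. Its modulus restricts to a density on $\mc M_{g,n}$.
\item The norm $\|e\|$ is the one that makes Deligne's isomorphism $\lambda^{12}\cong\ps{K_{\mc X},K_{\mc X}}$ an isometry. It is the Quillen norm $\|e\|_{L^2}Z_X(\mc X)$, up to a factor whose logarithm is affine in the genus~\cite{De2}.
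\item $\Pi(e)=|\det(\frac12\int_{c_i+\bar c_i}\eta_j)|$, where $(c_i)$ is a basis of $H_1(\Sigma,\Z)$.
\end{itemize}
The following objects do not depend on $e$:
\begin{equation}\label{eq:sigma}
{\rm vol}=|\mathfrak m(e)|\,\Pi(e)^{-13},\qquad \zeta=\big(\|e\|/\Pi(e)\big)^{1/2},\qquad \sigma=\zeta^{-25}\,{\rm vol}.
\end{equation}

At fixed topology $\zeta$ is a constant multiple of $Z_X(\Sigma)$. Indeed, $\|e\|_{L^2}^2/\Pi(e)^2$ is proportional to the Gram determinant $\Gamma$ of the harmonic forms representing a basis of $H^1(\Sigma,\Z)$. If $\Sigma$ is closed then $\Gamma=1$. Otherwise ${\det}'\Delta_{\mc X}={\det}'\Delta_{\rm Neu}\det\Delta_{\rm Dir}$, and $\Gamma\,{\det}'\Delta_{\rm Neu}/({\rm Area}\cdot\det\Delta_{\rm Dir})$ does not depend on the metric~\cite{RS}.

For closed surfaces the Belavin--Knizhnik theorem~\cite{BK,De2} says that $Z^{\rm gh}Z_X^{26}={\rm vol}$, again up to a factor whose logarithm is affine in $g$. Such factors only change $C_0$ and $K$ in Theorem~\ref{thm:closed}. We therefore normalize the Polyakov integrals by
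\begin{equation}\label{eq:defW}
\mc Z_g=\int_{\mc M_g}\sigma\,Z^M\ps1,\qquad W_{g,n}=\frac1{\sqrt{4\pi}}\int_{\mc M_{g,n}}\sigma\,Z^M\ps{L_1\cdots L_n}.
\end{equation}
The integrands are Weyl invariant. For the annulus, $\mc X=\C^*/q^\Z$ with $q=e^{-4\pi\tau}$. With $e=dz/z$ one has $\|e\|=\eta(2i\tau)^{-2}$ and $\Pi(e)=2\pi$, and $\mathfrak m(e)$ is $\eta(2i\tau)^{-24}dq/q$ divided by the volume $2\pi$ of the rotation group. Hence
\begin{equation}\label{eq:sigmaann}
\sigma=\sqrt{2/\pi}\;\eta(2i\tau)\,d\tau\quad\text{on }\mc M_{0,2}.
\end{equation}

\subsubsection{Degenerations}
We compactify $\mc M_{g,n}$ by letting the double become a stable curve, and cover the result by finitely many plumbing charts. In a chart each node $\mathsf e$ of the double has a parameter $q_{\mathsf e}$, and we put $T_{\mathsf e}=-\log|q_{\mathsf e}|$. The surface $\Sigma$ consists of \emph{pieces}, whose metrics vary in compact families, and of flat \emph{necks} of three kinds:
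\begin{itemize}
\item strips $[0,T]\times[0,\pi]$;
\item interior cylinders of circumference $2\pi$ and length $T$, each of which counts as two nodes;
\item cylinders of circumference $2\pi$ and length $T/2$ that end on a \emph{shrinking} boundary circle.
\end{itemize}
We use these metrics in Section~\ref{sec:loop}. Let $d\mathbf T$ be Lebesgue measure in the lengths, the twist angles and the remaining coordinates. If there is a single neck, $\hat\Sigma$ is the surface obtained by replacing it with caps of a fixed shape. The centres of the caps are denoted by $y_1,y_2$, or by $y$.

\begin{lemma}\label{lem:sigma}
In a small plumbing chart, $\sigma\leq C\prod_{\mathsf e}e^{-T_{\mathsf e}/24}\,d\mathbf T$. For any one non-separating strip $\mathsf e$, the bound holds with an extra factor $T_{\mathsf e}^{-1/2}$. For a single neck, as $T\to\infty$,
\[
\sigma\sim e^{-T/24}\,dT\;\hat\sigma\times
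\begin{cases}
\kk\,T^{-1/2}\,dy_1dy_2&\text{for a non-separating strip},\\
\kk\,dy_1dy_2&\text{for a separating strip},\\
\kk'\,d^2y&\text{for a shrinking circle}.
\end{cases}
\]
The constant $\kk$ is the same in the first two lines, and $\kk'$ depends only on whether $\hat\Sigma$ is closed.
\end{lemma}

\begin{proof}
Let $e$ be a frame of $\lambda$ on the chart, so that $\sigma=|\mathfrak m(e)|\,\|e\|^{-25/2}\,\Pi(e)^{-1/2}$. The Mumford form has double poles along the boundary. Our metric is a smooth metric on the relative dualizing sheaf, so the Deligne pairing has a continuous norm~\cite{Mor}. Hence $\|e\|\prod|q_{\mathsf e}|^{1/12}$ is continuous and positive. This gives the factors $e^{-T_{\mathsf e}/24}$.

For a single node take $e=\hat e\wedge\eta$, where $\eta$ has residues $\pm1$, or $e=\hat e$ if the node separates the double. The Mumford and Deligne isomorphisms on the moduli stacks of pointed stable curves over $\Z$ are unique up to sign, so they are compatible with clutching~\cite{Fre}. This gives
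\[
\mathfrak m(e)\sim\pm q^{-2}dq\wedge dy_1\wedge dy_2\wedge\mathfrak m(\hat e),\qquad |q|^{1/12}\|e\|\to\kk\,\|\hat e\| .
\]
Here $\kk$ is the local anomaly produced by replacing two cylindrical ends with caps. For a shrinking circle, $(y_1,y_2)=(y,\bar y)$.

It remains to study $\Pi$. Take the $\eta_j$ real, so that $\Pi$ is the determinant of the periods of the $\Re\eta_j$ on $\Sigma$. Let $\mc G$ be the graph of the pieces and of the necks that join them. The rates at which $\int\Re\eta$ grows along the necks, multiplied by their widths, form a circulation on $\mc G$. On the nodal surface, suppose that $\eta$ has zero circulation and that $\Re\eta$ has zero periods on every piece. Then $\Re\eta$ is the differential of a bounded Neumann harmonic function on each piece, so $\eta=0$.

By counting dimensions we get bases in which the period matrix is
\[
\begin{pmatrix}M+O(1)&O(1)\\O(1)&M'\end{pmatrix}.
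\]
Here $M'$ has an invertible limit, and $M$ is the Gram matrix of a basis of cycles of $\mc G$ for edge weights proportional to $T_{\mathsf e}$. Thus $\Pi\asymp\det M$. This is bounded below, and it is at least a multiple of $T_{\mathsf e}$ if $\mathsf e$ lies on a cycle. For a single neck, $\Pi/\hat\Pi$ is asymptotic to $T$ for a non-separating strip and to $1$ for a separating strip. For a shrinking circle it tends to $1$ if $\hat\Sigma$ is closed and to $2\pi$ otherwise.
\end{proof}

By (M2), $|Z^M|\leq C\prod e^{c_MT_{\mathsf e}/24}$, so $\sigma|Z^M|\leq C\prod e^{-\eps^2T_{\mathsf e}/4}d\mathbf T$. Lemma~\ref{lem:bound} bounds $\ps1$ and $\ps{B_\gamma(s)}$ uniformly. Hence the integrals~\eqref{eq:defW} converge absolutely when $2g-2+n>0$. They are holomorphic for $\Re x_j>0$. When the other variables are fixed, they are bounded and continuous on $\Re x_1\geq0$, and they are $O(1/x_1)$ as $x_1\to+\infty$.

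\section{The singular vector on a bordered surface}\label{sec:sing}

In this section $\Sigma\in\mc M_{g,n+1}$ with $2g-1+n>0$. The points $t,s$ lie on the circle numbered $0$. Its two arcs carry the data $(a,x)$ and $(b,-x)$, where $a\sim b$ and $x\in i\R$.

\subsection{Two adjoint operators}
Consider a local universal family of doubles, with a fibre coordinate $z$ near $t$. There is a unique tangent vector $v_t$ to moduli space that lifts to a vector field along the fibre which is holomorphic except for a pole $(z-t)^{-1}\partial_z$. Up to a constant, $v_t$ is the evaluation of quadratic differentials at $t$. In the chart the lift reads
\[
v_t+\Big(\frac1{z-t}+\xi(z,t)\Big)\partial_z
\]
with $\xi$ holomorphic. Let $u(\Sigma,t,s)$ be a tensor of weights $\Delta$ at $t$ and $\Delta'$ at $s$. We set
\[
\mc L_tu=v_tu+\xi(t,t)\,\partial_tu+\Delta\,\partial_z\xi(t,t)\,u,
\]
where $v_tu$ includes the Lie derivative at $s$ along the lift.

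Let $\Lambda$ be the Lagrangian subspace of $H_1(\mc X)$ spanned by the cycles $c+\bar c$. The Bergman kernel normalized on $\Lambda$ is $(z-z')^{-2}+\frac16S(z)+o(1)$, and this defines the projective connection $S$. Put
\[
\mc D^M=\frac{\gamma^2}4\partial_t^2+\mc L_t-\frac{c_M}{12}S(t),\qquad
\mc D^L=\frac{\gamma^2}4\partial_t^2-\mc L_t+\frac{c_L}{12}S(t).
\]
They act on tensors of weights $(h,h)$ and $(-1-h,1-h)$ respectively.

\begin{lemma}\label{lem:adjoint}
The operators $\mc D^M$ and $\mc D^L$ are transposes of each other with respect to ${\rm vol}\,dt\,ds$.
\end{lemma}

\begin{proof}
Since $c_M+c_L=26$, integration by parts reduces the claim to the vanishing of
\[
\Theta(t)={\rm div}\,v_t+\frac d{dt}\xi(t,t)+\partial_z\xi(t,t)+\frac{13}6S(t).
\]
The divergence is taken with respect to $\mathfrak m(e_\Lambda)$, where $e_\Lambda$ is the wedge product of the abelian differentials normalized on $\Lambda$. This expression makes sense on the complex moduli space of curves of genus $N\geq2$, for any $\Lambda$.

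First, $\Theta$ is a quadratic differential. Under a change of coordinate $\rho$, with $\varsigma=\rho''/\rho'$,
\[
\frac{\rho'(t)^2}{\rho'(z)(\rho(z)-\rho(t))}=\frac1{z-t}-\frac32\varsigma+\Big(\frac74\varsigma^2-\frac23\frac{\rho'''}{\rho'}\Big)(z-t)+\cdots .
\]
So the two terms containing $\xi$ acquire $-\frac{13}6$ times the Schwarzian derivative of $\rho$, which the last term cancels. If $\rho$ depends on the moduli, the additional terms cancel against the change in ${\rm div}\,v_t$.

Second, $\Theta$ does not depend on $\Lambda$. Let $\Omega$ be the period matrix. A symplectic change of basis divides $e_\Lambda$ by $\det(C\Omega+D)$ and adds $-2\pi i\,\eta^T(C\Omega+D)^{-1}C\eta$ to the Bergman kernel~\cite{Fay}. Rauch's formula reads $v_t\Omega_{ij}=-2\pi i\,\eta_i(t)\eta_j(t)$. So ${\rm div}\,v_t$ and $S$ change by $-13$ and $6$ times $v_t\log\det(C\Omega+D)$, and these changes cancel.

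Third, $\Theta$ extends to stable curves. Near such a curve choose $\Lambda$ to contain the vanishing cycles, and keep $t$ away from the nodes. Then $e_\Lambda$ is a frame, $S$ and $\xi$ are holomorphic, and $v_t$ is a holomorphic vector field tangent to the boundary divisor. Since $\mathfrak m(e_\Lambda)$ is a unit times a monomial in the $q_{\mathsf e}$, the function $\Theta$ is holomorphic. By Hartogs' theorem it also extends across the nodes.

Thus $\Theta$ is a one-form with logarithmic poles on the moduli stack of stable curves. Such forms inject into the first complex cohomology group of the open moduli stack~\cite{De1}. That group vanishes, because the mapping class group has finite abelianization.
\end{proof}

\subsection{The BPZ equations}
Define the tensors
\[
u^M=\zeta^{-c_M}Z^M_{ab}(t,s),\qquad u^L=\zeta^{-6Q^2}\ps\B,\qquad\text{so that}\quad u^Mu^L\,{\rm vol}=\sigma Z^M_{ab}\ps\B .
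\]
They have no Weyl anomaly. The stress tensor of the Neumann free field is $S/12$; see~\eqref{eq:Rdot}. Therefore (M1) gives $\mc D^Mu^M=0$.

\begin{proposition}\label{prop:BPZ}
On $\{t\neq s\}$ one has $\mc D^Lu^L=0$ in the sense of distributions.
\end{proposition}

\begin{proof}
We transfer Theorem~\ref{thm:A} to $\Sigma$ by a local surgery. Choose a chart in which $t=0$ and which contains the closed unit half-disk $U$, with $s\notin U$. Let $\mc C$ be the unit half-circle. Let $t_\tau$ be a Brownian motion of variance $\gamma^2\tau/2$, and solve the reverse Loewner equation $\partial_\tau f_\tau=-1/(f_\tau-t_\tau)$, $f_0={\rm id}$. We stop all processes when $\tau+|t_\tau|$ reaches a small fixed value.

Let $U_\tau\subset\bar\H$ be the region enclosed by $f_\tau(\mc C)$. Gluing $U_\tau$ to $\Sigma\setminus U$ by $f_\tau$ gives a surface $\Sigma_\tau$. Gluing it to $(\bar\H\cup\infty)\setminus U$ gives a disk $\D_\tau$. We keep the exterior metrics fixed, and use the same metric on $U_\tau$ in both surfaces, Euclidean near $t_\tau$.

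\emph{Step 1: gluing.} Let $\varphi$ be the trace of $\Phi$ on $\mc C$. Its free law for $\Sigma_\tau$ has density $R_\tau^{-1}e^{-(\varphi,\mathsf D\varphi)/2}$ with respect to its free law for $\D_\tau$. Here $\mathsf D$ is the difference of the two exterior Dirichlet-to-Neumann forms. It is smoothing, kills constants and does not depend on $\tau$. The normalization is $R_\tau=\det(1+\mathsf C_\tau\mathsf D)^{-1/2}$, where $\mathsf C_\tau$ is the covariance of $\varphi$ for $\D_\tau$. By the gluing formula for determinants~\cite{GRW}, $Z_X(\Sigma_\tau)/Z_X(\D_\tau)$ is a constant multiple of $R_\tau$.

Let $\mathsf N_\tau(d\varphi)$ be the free law for $\D_\tau$, multiplied by $Z_X(\D_\tau)^{-6Q^2}$ and by the conditional expectation, given $\varphi$, of all the factors located in $U_\tau$. These include $B_{\beta_*}(t_\tau)$. By the Markov property,
\begin{equation}\label{eq:glue}
R_\tau^{c_L}\,u^L(\Sigma_\tau,t_\tau,s)=\int\mc A(\varphi)\,\mathsf N_\tau(d\varphi)
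\end{equation}
for a function $\mc A$ that does not depend on $\tau$. Setting the boundary cosmological constants to zero shows that $\int|\mc A|\,d|\mathsf N_\tau|$ is bounded.

\emph{Step 2: $\E\mathsf N_\tau=\mathsf N_0$.} On $\D_\tau$ take the boundary cosmological constant to be zero outside $U_\tau$. This amounts to two insertions of weight zero. Add fixed exterior bulk insertions that ensure the Seiberg bounds, and insertions $V_{\alpha_j}(z_j)$ with $z_j\in\mc C$ and small $\alpha_j\geq0$. By Weyl covariance, Theorem~\ref{thm:A} and It\^o's formula, the resulting correlation function times $Z_X(\D_\tau)^{-6Q^2}$ is a bounded martingale.

Let $\sum\alpha_j\delta_{z_j}$ run through the Riemann sums of a smooth function $\phi\geq0$ with compact support in the open arc $\mc C$. After Girsanov's theorem the Coulomb factors converge, and the chaos densities converge and stay bounded below. Dominated convergence gives
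\[
\E\int e^{(\varphi,\phi)}\mc A_0\,d\mathsf N_\tau=\int e^{(\varphi,\phi)}\mc A_0\,d\mathsf N_0,
\]
where $\mc A_0>0$ is the conditional weight of the exterior. These Laplace transforms determine a finite complex measure, so $\E\mathsf N_\tau=\mathsf N_0$. Hence~\eqref{eq:glue} has constant expectation.

\emph{Step 3: the generator.} Let $G_\H,G_\Sigma$ be the Neumann Green functions, and put $\mathsf p(z)=\partial_tG_\H(t,z)=2\Re\frac1{z-t}$. Differentiating $G_\H(f_\tau(z),f_\tau(z'))$ gives $\dot{\mathsf C}=-\frac12\mathsf p\otimes\mathsf p$. At $\tau=0$ we get
\begin{equation}\label{eq:Rdot}
\frac d{d\tau}\log R_\tau=\frac14\big(\mathsf p,\mathsf D(1+\mathsf C_0\mathsf D)^{-1}\mathsf p\big)=-\frac14\,\partial_t\partial_{t'}(G_\Sigma-G_\H)\big|_{t'=t}=\frac{S(t)}{12}.
\end{equation}
The second equality is the change of covariance under a Gaussian tilt. For the third, note that $\partial_z\partial_tG_\Sigma(z,t)\,dz$ is a real meromorphic form on $\mc X$ with principal part $-(z-t)^{-2}dz$ and imaginary periods. Its periods on $\Lambda$ are also real, hence zero. So it is minus the Bergman kernel.

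At $\tau=0$ the pointed surface moves along minus the lift of $v_t$. For a smooth tensor $u$, It\^o's formula and~\eqref{eq:Rdot} therefore show that $\E[R_\tau^{c_L}u(\Sigma_\tau,t_\tau,s)]$ has derivative $\mc D^Lu$ at $0$. By Step 2, the real and imaginary parts of the continuous tensor $u^L$ are viscosity solutions of $\mc D^Lu=0$. For linear degenerate elliptic equations with smooth coefficients, continuous viscosity solutions are distributional solutions~\cite{Ish}.
\end{proof}

\subsection{The remainder term at coinciding points}
Take the metric flat near the boundary. Suppose that the arc with data $(b,-x)$ is short, of length $r$, and write $\ps\B=r^\nu l(r)$ with $s$ fixed.

\begin{proposition}\label{prop:OPE}
Locally uniformly in $(\Sigma,s)$ one has $|l''(r)|\leq Cr^{2/m-1}$. As $r\to0$,
\[
l(r)\to\ps{B_{\beta_*+\beta}(s)},\qquad r^{1-2/m}\,l''(r)\to\kk\,\big(2w(x)+\nn\,w(-x)\big)\ps{B_\gamma(s)} .
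\]
On the right-hand sides the whole circle has cosmological constant $x$.
\end{proposition}

\begin{proof}
We take $s=0$ and $t=r$; the other orientation is treated in the same way.

\emph{Step 1: differentiation.} After Girsanov's theorem, $B_{\beta_*}(t)$ multiplies the area density by $|z-t|^2$ and the length density by $|u-t|$, up to smooth factors. The first limit follows by dominated convergence. The function $x(u)|u-t|$ is affine in $t$, because $x(\cdot)$ changes sign at $t$. So the potential is almost surely smooth in $t$. By Fubini's theorem and the bounds below,
\[
r^\nu l''(r)=\ps{\B\,(\mc J^2-\mc J')}+\text{error},
\]
where, integrating over a fixed neighbourhood of $s$,
\[
\mc J=\int\frac{x(u)\,dL(u)}{t-u}+2\mu\int\Re\frac{dA(z)}{t-z},\qquad \mc J'=2\mu\int\frac{dA(z)}{|t-z|^2}.
\]
The error collects the terms in which a derivative falls on a smooth factor.

Let $\|\cdot\|_2$ be the $L^2$ norm for the positive measure $r^{-\nu}\ps{\B\,\cdot\,}$ with zero boundary cosmological constants. Apply Lemma~\ref{lem:cell}, together with $A^2e^{-\mu A}\leq CAe^{-\mu A/2}$. The part of $\mc J$ that comes from a cell has squared norm at most $C\varrho\,(\varrho_t\varrho_s)^{p-2}$. The corresponding part of $\mc J'$ has mean bounded by the same quantity.

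Since $1<p<\frac32$, these bounds decay geometrically away from the scale $\varrho\asymp r$, where they are of order $r^{2/m-1}$. This proves the bound on $l''$. It also shows that the error is $O(r^\nu(1+\|\mc J\|_2))=o(r^{\nu+2/m-1})$.

For the same reason we may insert cutoffs $\varpi(z/r)$ in $\mc J$ and $\varpi(z/r)^2$ in $\mc J'$, and let $\varpi\uparrow1$ at the end. Here $0\leq\varpi\leq1$ is continuous with compact support in $\bar\H\setminus\{0,1\}$.

\emph{Step 2: a disk bubbles off.} Put $L_\varpi=\int\varpi(u/r)\,dL$ and $A_\varpi=\int\varpi(z/r)\,dA$. With $\ps\cdot^+$ as in Lemma~\ref{lem:cell}, consider the measures of bounded mass
\[
\mathsf m_r^L=r^{-\nu-2p+1}\ps{\B\,L_\varpi^2\,\cdot\,}^+,\qquad \mathsf m_r^A=r^{-\nu-2p+1}\ps{\B\,A_\varpi\,\cdot\,}^+ .
\]
They are integrals over $(u,\delta)$ of correlation functions with an additional insertion $B_\gamma(u-\delta)B_\gamma(u+\delta)$ or $V_\gamma(u+i\delta)$. View the half-annulus about $u$, between the radius $3\delta$ and a fixed radius, as a strip of length $T=\log(1/\delta)+O(1)$. It contains $t$ and $s$, and it joins $\Sigma$ to a disk that carries the additional insertion. This disk satisfies the Seiberg bounds because $\frac32\gamma>Q$.

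By Lemma~\ref{lem:cell}, only the range $T=2\log\frac1r+O(\sqrt{\log(1/r)})$ contributes. In this range Lemma~\ref{lem:neck} applies. The change of metric produces a constant times
\[
e^{-Q^2T/4}\,\delta^{-2}\,|t-u|^{1+h}|s-u|^{h-1},
\]
and the quantity $\mathsf s$ of that lemma equals $r/\sqrt{|t-u||s-u|}$. Since $Q^2-\eps^2=4$ and $|d\delta|=\delta\,dT$, the exponentials in $T$ cancel. The remaining Gaussian integral over $T$ tends to a constant.

Rescale $u$ by $r$. By Theorem~\ref{thm:B}(i), $\mathsf m_r^A$ converges weakly to
\[
\kk\,\varpi(u)\,|u-1|^p|u|^{p-2}du\ \otimes\ A\,e^{-\mu A/2}\,\mathsf M(dL,dA)\ \otimes\ \ps{B_\gamma(s)\,\cdot\,}^+ .
\]
Here $(L,A)$ are the length and the area of the bubble, which is concentrated at $u$. Under $\mathsf M$ the length has law $\ell^{-1-p}d\ell$, and $A/L^2$ is inverse gamma of shape $p$ and scale $1/(4\mu)$. The measure $\mathsf m^L_r$ converges too. Since $A_\varpi\mathsf m_r^L=L_\varpi^2\mathsf m_r^A$, its limit is given by the same expression with $\varpi A$ replaced by $\varpi^2L^2$.

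\emph{Step 3: the limit.} With the cutoffs in place,
\[
\frac{r^2(\mc J^2-\mc J')}{L_\varpi^2+A_\varpi}\;e^{-\mu A(\Sigma)/2-\int x\,dL}
\]
is bounded. Integrating it against $\mathsf m_r^L+\mathsf m_r^A$ and letting $\varpi\uparrow1$, we obtain
\[
r^{1-2/m}l''(r)\to\kk\,\ps{B_\gamma(s)}\int_\R|u(u-1)|^{p-2}\,\Upsilon(x(u))\,du .
\]
Here $x(u)=-x$ on $(0,1)$ and $x(u)=x$ elsewhere, and $\Upsilon(x)=\int[(xL+2\mu A)^2-2\mu A]e^{-xL-\mu A}d\mathsf M$.

The function $\tilde w=\int(e^{-xL-\mu A}-1+xL)\,d\mathsf M$ is homogeneous of degree $p$ in $(x,\sqrt\mu)$, so $\Upsilon=p(p-1)\tilde w$. Its second derivative in $x$ is proportional to
\[
\int_0^\infty\ell e^{-x\ell}K_p(\ell)\,d\ell=-\frac{\pi}{p\sin\pi p}\,w''(x),
\]
where $K_p$ is the Bessel function. Both $\tilde w$ and $w$ equal a multiple of $x^p$ plus $o(1)$ as $x\to+\infty$. Hence $\tilde w=\kk\,w$.

Finally, the integral of $|u(u-1)|^{p-2}$ is $I_{\rm o}$ over $(0,1)$ and $2I_{\rm s}$ over the complement, where
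\begin{equation}\label{eq:I}
I_{\rm s}=\frac{\Gamma(\frac1m)\Gamma(1-\frac2m)}{\Gamma(1-\frac1m)},\qquad I_{\rm o}=\frac{\Gamma(\frac1m)^2}{\Gamma(\frac2m)}=\nn\,I_{\rm s}.
\end{equation}
This gives the stated limit.
\end{proof}

For $f\in C_c^\infty(\mc M_{g,n+1})$ define
\[
\mathfrak J_{ab}(f;x)=\int\sigma\iint Z^M_{ab}(t,s)\,\ps\B\,(v_tf)\,dt\,ds .
\]
The singularity $|t-s|^{-2/m}$ is integrable. The next statement is our equation of motion on moduli space.

\begin{theorem}\label{thm:eom}
One has $\mathfrak J_{ab}(f;x)=\mathfrak R_{ab}(f;x)+\mathfrak R_{ba}(f;-x)$, where
\[
\mathfrak R_{ab}(f;x)=\kk\,d_b\,\big(2w(x)+\nn\,w(-x)\big)\int f\,\sigma\,Z^M\ps{L_0}+G_{ab}(f;x).
\]
In the integral the circle $0$ has data $(a,x)$. The function $G_{ab}(f;\cdot)$ is bounded and continuous on $\Re x\geq0$ and holomorphic in the interior, and $\sum_{b\sim a}G_{ab}=0$.
\end{theorem}

\begin{proof}
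Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$, with $\int\chi'(r)r^{-2/m}dr=0$. Put $\chi_\delta=\chi(|t-s|/\delta)$. Test Proposition~\ref{prop:BPZ} against $f\chi_\delta u^M$. By Lemma~\ref{lem:adjoint}, and because $\mc D^Mu^M=0$ and $f$ does not depend on $t$,
\[
0=\int u^L\Big(\chi_\delta\,u^M\,v_tf+f\,[\mc D^M,\chi_\delta]u^M\Big){\rm vol}\,dt\,ds .
\]
The first term tends to $\mathfrak J_{ab}(f;x)$. The second has one contribution from each side of $s$.

Consider the side where the arc $(b,-x)$ is short, and write $Z^M_{ab}=r^{-2h}l_M(r)$. We have $\mc L_tr=1/r+O(r)$. After one integration by parts in $r$, the contribution is the integral against $f\sigma\,ds$ of
\[
-\frac{\gamma^2}4\int\partial_r\chi_\delta\;r^{-2/m}\big(l_Ml'-l\,l_M'+O(r)\big)\,dr .
\]
The terms in $l_Ml/r$ have cancelled because $\frac{\gamma^2}4(\nu+2h)=1$.

By (M2) and (M3), $l_M(r)=d_bZ^M+r^{1+2/m}l_{ab}+O(r^2)$ with $\sum_{b\sim a}l_{ab}=0$, and this expansion can be differentiated. By Proposition~\ref{prop:OPE},
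\[
l'(r)=l'(0)+\kk\,\big(2w(x)+\nn w(-x)\big)\ps{B_\gamma(s)}\,r^{2/m}+o(r^{2/m}).
\]
The divergent term with $l'(0)$ vanishes by the choice of $\chi$. Dominated convergence gives the limit $-\mathfrak R_{ab}(f;x)$, in which $G_{ab}$ is a fixed multiple of $\int f\sigma\oint l_{ab}\ps{B_{\beta_*+\beta}(s)}ds$. The other side gives $-\mathfrak R_{ba}(f;-x)$.
\end{proof}

\section{The boundary of moduli space and the loop equations}\label{sec:loop}

\subsection{The remainder terms at nodal surfaces}
We now let $f$ tend to $1$. Let $\mathsf T$ be minus the logarithm of the norm of the canonical section of the boundary divisor, for some smooth Hermitian metric. In each plumbing chart, $\mathsf T-\sum T_{\mathsf e}$ is smooth up to the boundary. Put $f_R=\chi(\mathsf T/R)$, where now $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

From here on $\mathfrak J_{ab}$ and $\mathfrak R_{ab}$ include an insertion of $L_1\cdots L_n$. All our bounds are uniform in $\Re x_j\geq0$, so by Cauchy's formula this insertion may be made at the end. Let $\mc Q^\circ$ and $\mc T^\circ$ be $\mc Q$ and $\mc T$ without the terms that contain $W_{0,1}$.

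\begin{proposition}\label{prop:flux}
The numbers $\mathfrak J_{ab}(f_R;x)$ are bounded uniformly in $R\geq1$ and $x\in i\R$, and
\[
\lim_{R\to\infty}\mathfrak J_{ab}(f_R;x)=\kk\Big(d_ad_b\,\mc P-\frac{d_b}{\nn d_a}\mc T_a^\circ(x)-\frac{d_a}{\nn d_b}\mc T_b^\circ(-x)-\mc Q^\circ_{ab}(x,-x)\Big).
\]
The quantity $\mc P$ does not depend on $a$, $b$ or $x$. For $n=0$ and $g\geq2$ it equals $-\kk'\partial_\mu\mc Z_g$.
\end{proposition}

\begin{proof}
We have $v_tf_R=R^{-1}\chi'(\mathsf T/R)\,v_t\mathsf T$, and $v_t\mathsf T$ is a quadratic differential that is bounded in the plumbing metrics. Far from the ends of a neck it tends to $(dz/z)^2$, where $z$ is the plumbing coordinate. This is equal to $1$ on the sides of a strip and to $-1$ on a shrinking circle.

\emph{Step 1: domination.} The points $t,s$ cut the strips into segments. Call a segment \emph{mixed} if its two sides have different labels. By (M2),
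\[
|Z^M_{ab}|\leq C\,\big(1\wedge{\rm dist}(t,s)\big)^{-2h}\;e^{-h\,(\text{total mixed length})}\prod_{\mathsf e}e^{c_MT_{\mathsf e}/24}.
\]
Combine this with Lemmas~\ref{lem:sigma} and~\ref{lem:bound}. A segment that carries a current $j$ contributes, per unit length, the factor
\[
\exp\big(j^2-\eps^2/4-h\,\mathbf 1_{\rm mixed}\big).
\]
By~\eqref{eq:numbers}, a mixed segment gives exponential decay as long as $|j|\leq1/\gamma$. The charges of $t$ and $s$ are $-1/\gamma$ and $\beta/2\in(0,1/\gamma)$. There are three cases.

(a) The two points lie on a shrinking circle. Its cylinder carries the current $\eps$, and the exponentials in its length cancel exactly. All other necks give exponential decay.

(b) The two points lie in one strip, and the segment between them, of length $d$, is mixed. Let $T_1,T_2$ be the lengths of the outer segments. Send the fractions $T_2/(T_1+T_2)$ and $T_1/(T_1+T_2)$ of the total charge $-\eps$ through them. The middle current then lies between $\beta/2$ and $1/\gamma$. For some $\eta>0$, the strip contributes at most
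\[
C\,T^{-1/2}\,(1\wedge d)^{-2/m}\,e^{-\eta d}\exp\Big(-\frac{\eps^2(T_1-T_2)^2}{4(T_1+T_2)}\Big).
\]
The factor $T^{-1/2}$ comes from Lemma~\ref{lem:sigma} if the strip is non-separating, and from Lemma~\ref{lem:bound} if it is separating. The integral of this bound over $t,s$ is bounded. All other necks give exponential decay. If an outer segment is mixed, this strip also gives exponential decay.

(c) In every other case, each of the two points lies in a piece or is joined to a piece by a mixed segment. Send its charge along that segment. Then all necks give exponential decay.

Since $R^{-1}\int|\chi'(\mathsf T/R)|\,d\mathsf T$ is constant, the uniform bound follows. The bounds also show that configurations with a second long neck contribute arbitrarily little, uniformly in $R$. So we may compute the limit by dominated convergence with a single neck, in cases (a) and (b). As the bounds hold for $|Z^M_{ab}|$ and zero boundary cosmological constants, the limiting integrals converge absolutely.

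\emph{Step 2: strips.} Both outer segments are unmixed, say with labels $a'$ and $a''$, and only their vacuum states survive. By (M2) and (M3),
\[
e^{-c_MT/24}Z^M_{ab}\to\kk\,\frac{d_ad_b}{d_{a'}d_{a''}}\;\mathsf s^{-2h}\,Z^M(\hat\Sigma).
\]
Here $\mathsf s=2\sinh\frac d2$ if $t,s$ are on the same side, and $\mathsf s=2\cosh\frac d2$ if they are on opposite sides. Multiply by the asymptotics of Lemmas~\ref{lem:sigma} and~\ref{lem:neck}. The integral over the position of the pair gives $\sqrt{\pi T}/\eps$, and all dependence on $T$ disappears. The integral over the relative position is
\[
\int_0^\infty(2\sinh\tfrac u2)^{-2/m}du=I_{\rm s}\qquad\text{or}\qquad\int_\R(2\cosh\tfrac u2)^{-2/m}du=I_{\rm o}=\nn I_{\rm s}.
\]
Since $\int\chi'=-1$, a strip contributes
\[
-\kk\,I\,\frac{d_ad_b}{d_{a'}d_{a''}}\int\hat\sigma\,Z^M(\hat\Sigma)\iint\ps{B_\gamma(y_1)B_\gamma(y_2)}\,dy_1dy_2,\qquad I\in\{I_{\rm s},I_{\rm o}\},
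\]
with an extra factor $(4\pi)^{-1/2}$ if $\hat\Sigma$ is disconnected. The normalization~\eqref{eq:defW} absorbs this factor. The points $y_1,y_2$ are ordered by the orientation of the side that contains $t$.

If $t,s$ are on opposite sides, the cut splits the circle $0$ into two circles with data $(a,x)$ and $(b,-x)$. Summing over the topological types of $\hat\Sigma$ gives $I_{\rm o}\mc Q^\circ_{ab}(x,-x)$.

Suppose that $t,s$ are on the same side and that the arc between them has label $b$. Then $a'=a''=a$. If the other side lies on the circle $0$, we get $I_{\rm s}\frac{d_b}{d_a}\mc Q^\circ_{aa}(x,x)$. If it lies on a circle $j$ with $a_j=a$, the cut merges the two circles, and $y_1,y_2$ separate arcs with constants $x$ and $x_j$. Integrating over $y_1,y_2$ then weights the merged circle, of length $L$, by
\[
L\int_0^Le^{-x\ell-x_j(L-\ell)}d\ell=L\,\frac{e^{-xL}-e^{-x_jL}}{x_j-x}.
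\]
The insertion of $L_j$ acts as $-\partial_{x_j}$, so the total is $I_{\rm s}\frac{d_b}{d_a}\mc T_a^\circ(x)$. An arc of label $a$ between $t$ and $s$ gives $I_{\rm s}\frac{d_a}{d_b}\mc T_b^\circ(-x)$ in the same way.

\emph{Step 3: the shrinking circle.} Only the closed vacuum survives. If $d$ is the angle between $t$ and $s$, then
\[
e^{-c_MT/24}Z^M_{ab}\to\kk\,d_ad_b\,(2\sin\tfrac d2)^{-2h}Z^M(\hat\Sigma).
\]
Lemmas~\ref{lem:sigma} and~\ref{lem:neck} give a positive constant times $d_ad_b\int\hat\sigma\,Z^M\int\ps{V_\gamma(y)}d^2y$. For $n=0$ the last integral is $-\partial_\mu\mc Z_g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loop}}
Apply Theorem~\ref{thm:eom} to $f_R$ and use Proposition~\ref{prop:flux}. For any $K$ in~\eqref{eq:disk}, the coefficient of $W_g(a,x;J)$ in $\frac{d_b}{\nn d_a}\mc T_a(x)+\mc Q_{ab}(x,-x)$ is
\[
\frac{K\,d_b}{\nn}\big(2w(x)+\nn\,w(-x)\big).
\]
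This is the combination that appears in Theorem~\ref{thm:eom}. So for one value $K>0$, independent of the topology, the remainder terms at coinciding points supply exactly the disk terms. We obtain
\begin{multline}\label{eq:edge}
\frac{d_b}{\nn d_a}\mc T_a(x)+\frac{d_a}{\nn d_b}\mc T_b(-x)+\mc Q_{ab}(x,-x)\\
=d_ad_b\,\mc P-\kk\lim_{R\to\infty}\big(G_{ab}(f_R;x)+G_{ba}(f_R;-x)\big).
\end{multline}
The expression under the limit is $O(1+|x|^2)$ on $i\R$, uniformly in $R$.

Sum~\eqref{eq:edge} over all pairs $a\sim b$ with $a$ odd. The terms $G$ cancel. Since $\sum_{b\sim a}d_b=\nn d_a$, we get~\eqref{eq:L2}.

Now fix $a$ and sum over $b\sim a$, so that the terms $G_{ab}$ cancel. By the maximum principle, the functions $(1-x)^{-2}\sum_bG_{ba}(f_R;-x)$ are uniformly bounded on the left half-plane. So the right-hand side lies in $\mc H_-$. The functions $\mc T_b(-x)$ also lie in $\mc H_-$, and~\eqref{eq:L1} follows.\qed

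\section{Solving the loop equations}

We first rewrite the topological recursion in the variables $(a,x)$. Put
\[
\widetilde W_{g,n}=K^{2-2g-n}\,\omega_{g,n}[a_1,x_1;\dots;a_n,x_n],
\]
except for the annulus, where
\[
\widetilde W_{0,2}(a,x;b,x')=\omega_{0,2}[a,x;b,x']-\frac{\min(a,b)\,\epsilon_a\epsilon_b}{(\epsilon_ax-\epsilon_bx')^2}.
\]
We use the following properties of~\eqref{eq:TR} in the stable cases~\cite{EO,BEO}. The forms $\omega_{g,n}$ are symmetric and have poles only at the zeros of $d\xx$. At these points $\omega_g(z,J)+\omega_g(z^*,J)$ is regular. So is the bracket in~\eqref{eq:TR} divided by $d\xx^2$, once the terms with $\omega_{0,1}$ are restored.

The roots $z_a$ and $z_{a+1}$ are exchanged across the cut $(-1)^a\xx\geq1$. Hence $\widetilde W_{g,n}$ is holomorphic on $\C\setminus(-\infty,-1]$ in each variable, and it vanishes for the labels $0$ and $m$. By definition, for any one-form $\omega$,
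\begin{equation}\label{eq:sheets}
\frac{\omega(z_a(\epsilon_ax))}{dx}=\omega[a,x]+\omega[a-1,-x],\qquad-\frac{\omega(z_{a+1}(\epsilon_ax))}{dx}=\omega[a,x]+\omega[a+1,-x].
\end{equation}
We also have $\omega_{0,1}[1,x]=w(x)$ and $\omega_{0,1}[a+1,x]-\omega_{0,1}[a-1,x]=2\cos(a\pi/m)\,w(x)$. Therefore $\widetilde W_{0,1}=W_{0,1}$.

\subsection{A uniqueness lemma}
For functions $D_1,\dots,D_{m-1}$ put $D_0=D_m=0$ and
\[
(\mc SD)_a(u)=\sin u\,\big(2D_a(-\cos u)+D_{a-1}(\cos u)+D_{a+1}(\cos u)\big),\qquad \Re u=\frac\pi2 .
\]

\begin{lemma}\label{lem:unique}
Let the $D_a$ be continuous and polynomially bounded on $\Re x\geq0$ and holomorphic in the interior, with $D_1(x)=O(1/x)$ as $x\to+\infty$. Suppose that each $(\mc SD)_a$ is the boundary value of an even holomorphic function on $|\Re u|<\frac\pi2$ that is bounded by a polynomial in $|\cos u|$. Then all the $D_a$ vanish.
\end{lemma}

\begin{proof}
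Write $z=\cos\vartheta$ with $m\vartheta=a\pi-u$ and $|\Re u|<\frac\pi2$. In this region consider the holomorphic form
\[
\tfrac12\Big((\mc SD)_a(u)+\sin u\,\big(D_{a-1}(\cos u)-D_{a+1}(\cos u)\big)\Big)du .
\]
In the regions $|\Re\vartheta|<\frac\pi{2m}$ and $|\Re\vartheta-\pi|<\frac\pi{2m}$ take $D_1(\xx)\,d\xx$ and $-\epsilon_{m-1}D_{m-1}(\epsilon_{m-1}\xx)\,d\xx$ respectively. These regions tile the $z$-plane.

By evenness, the boundary values from both sides of each interface are the right-hand sides of~\eqref{eq:sheets}, with $D_a(x)$ in place of $\omega[a,x]$. By Morera's theorem the forms glue to an entire form. It has polynomial growth, so it is a polynomial times $dz$. It is $O(dz/z)$ along the positive axis, hence zero. By~\eqref{eq:sheets}, $D_1,D_2,\dots$ vanish in turn.
\end{proof}

\subsection{The annulus}
The next computation is known in physics~\cite{KOPSS}. We include it because we need its normalization.

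\begin{lemma}\label{lem:annulus}
$W_{0,2}=\widetilde W_{0,2}$.
\end{lemma}

\begin{proof}
By (M2), $Z^M$ is a sum of characters $\chi_j(i/2\tau)$. The Rocha-Caridi formula reads
\[
\eta(2i\tau)\,\chi_j\Big(\frac i{2\tau}\Big)=\frac1{\sqrt{2\tau}}\sum_{l\in\Z}\sum_\pm\pm\exp\Big(-\frac{\pi p}{4\tau}\big(2ml+j\mp\tfrac1p\big)^2\Big).
\]
Use~\eqref{eq:sigmaann} and the identity $\int_0^\infty\tau^{-1/2}e^{-\pi\alpha^2\tau-\pi\alpha'^2/\tau}d\tau=e^{-2\pi|\alpha\alpha'|}/|\alpha|$. Summing two geometric series gives
\[
\int\sigma\,\chi_j\,e^{-\pi\tau P^2/p}=\frac{4\sinh(\pi P/p)}{\sqrt\pi\,\gamma P}\;\frac{\sinh\pi P(m-j)}{\sinh\pi Pm}.
\]
For $a\leq b$, the sum of the last fraction over the values of $j$ in (M2) is
\[
\mathsf G_{ab}(P)=\frac{\sinh(\pi Pa)\,\sinh\pi P(m-b)}{\sinh(\pi P)\,\sinh(\pi Pm)} .
\]
Extended by symmetry, it satisfies $2\cosh(\pi P)\mathsf G_{ab}-\sum_{a'\sim a}\mathsf G_{a'b}=\delta_{ab}$. Theorem~\ref{thm:B}(ii) now yields
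\[
W_{0,2}(a,x;b,x')=\int_\R\frac{\partial_x\cosh (P\theta)\;\partial_{x'}\cosh (P\theta')}{P\sinh\pi P}\,\mathsf G_{ab}(P)\,dP .
\]

Fix $b$ and $x'\in(0,1)$. Then $\sin\theta\cdot W_{0,2}$ is bounded and holomorphic for $|\Re\theta|\leq\frac{3\pi}2$. Taking $\theta=\pi-u$, we see that $\mc SW_{0,2}$ extends to $|\Re u|\leq\frac\pi2$. The recursion for $\mathsf G$ and the identity $\int_\R\frac{\cosh P\theta-1}{P\sinh\pi P}dP=-2\log\cos\frac\theta2$ give
\[
(\mc SW_{0,2})_a(u)-(\mc SW_{0,2})_a(-u)=-\frac{2\,\delta_{ab}\sin u}{(\cos u+x')^2}.
\]
By~\eqref{eq:sheets}, $\widetilde W_{0,2}$ satisfies the same relation, with the right-hand side coming from the subtracted term. Apply Lemma~\ref{lem:unique} to the difference, and continue analytically in $x'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:open}}
We first check that $\widetilde W$ satisfies~\eqref{eq:L1}. Take $x_j\in(0,1)$. The left-hand side of~\eqref{eq:L1}, formed with $\widetilde W$, is holomorphic on the left half-plane minus $(-\infty,-1]$ and grows polynomially at infinity.

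Consider the bracket in~\eqref{eq:TR}, with $\omega_{0,1}$ restored, at the pair $z_a(\epsilon_ax),z_{a+1}(\epsilon_ax)$. Multiply it by $-K^{2-2g-n}/dx^2$, and apply $[a_j,x_j]$ in the other variables. The result is symmetric in the two roots and regular at $x=-1$, so it is regular along the whole cut.

Expand this expression by~\eqref{eq:sheets}. It equals $\mc Q_{aa}(x,x)+\sum_{b\sim a}\mc Q_{ab}(x,-x)$, plus terms that are regular along the cut, plus the terms produced by the subtraction in $\widetilde W_{0,2}$. In the latter, $\widetilde W_g(a,x;J\setminus j)$ is absent if $a_j<a$ and cancels if $a_j>a$. If $a_j=a$ it has coefficient $(x-x_j)^{-2}$, as it does in $\mc T_a$. This proves~\eqref{eq:L1} for $\widetilde W$.

We conclude by induction on the Euler characteristic, starting from Lemma~\ref{lem:annulus}. Let $D_a(x)=(W_g-\widetilde W_g)(a,x;J)$. By the induction hypothesis, subtracting the two equations~\eqref{eq:L1} leaves
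\[
\big(2w(x)+\nn\,w(-x)\big)D_a(x)+w(x)\sum_{b\sim a}D_b(-x)\in\mc H_- .
\]
Since $w(-x)D_b(-x)\in\mc H_-$, this says that
\[
\big(2w(x)+\nn\,w(-x)\big)\Big(2D_a(x)+\sum_{b\sim a}D_b(-x)\Big)\in\mc H_- .
\]
For $x=-\cos u$ the first factor is $2\sin(\pi p)\sin(pu)$. As $1<p<2$, the function $\sin u/\sin(pu)$ is even, holomorphic and bounded on $|\Re u|\leq\frac\pi2$. So Lemma~\ref{lem:unique} applies, and $D=0$.\qed

\subsection{Proof of Theorem~\ref{thm:closed}}
Let $g\geq2$ and
\[
\mc E(z)=\omega_{g-1,2}(z,z)+\sum_{g_1+g_2=g}\omega_{g_1,1}(z)\,\omega_{g_2,1}(z).
\]
By Theorem~\ref{thm:open} and~\eqref{eq:sheets}, equation~\eqref{eq:L2} becomes
\begin{equation}\label{eq:final}
\frac{K^{2-2g}}2\sum_{k=1}^m\frac{\mc E(z_k(x))}{dx^2}=-C_1\,\partial_\mu\mc Z_g .
\end{equation}
The stable forms are regular at $z=\infty$. Write $\omega_{g,1}=(c_gz^{-2}+O(z^{-3}))\,dz$, so that $\mc E=2\yy\,d\xx\,\omega_{g,1}+O(z^{-4})\,dz^2$. Since $\yy/\xx'\sim2z^2/m$, letting $x\to\infty$ in~\eqref{eq:final} gives
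\[
2K^{2-2g}c_g=-C_1\,\partial_\mu\mc Z_g .
\]

The left-hand side of~\eqref{eq:final} is constant, so $\xx\,\mc E/d\xx$ has no residue at infinity. The same then holds for $\xx\yy\,\omega_{g,1}$. One checks that
\[
\Psi=\frac m{2m+1}\big(\xx\yy-(m+1)z\big)
\]
is a primitive of $\yy\,d\xx$. The residue theorem now gives
\[
F_g=\frac{m(m+1)}{(2m+1)(2g-2)}\,c_g .
\]
A shift of $\mathbf c$ shows that $\mc Z_g$ is homogeneous in $\mu$ of degree $(2-2g)Q/\gamma=(1-g)(2+\frac1m)$. Hence $-\partial_\mu\mc Z_g=(2g-2)\frac Q{\gamma\mu}\mc Z_g$. The factors $2g-2$ cancel, and $\mc Z_g=C_0K^{2-2g}F_g$ with $C_0>0$ independent of $g$.\qed

\appendix

\section{Technical estimates}

We use two standard facts about chaos measures. The area of a disk has negative moments of all orders. The area and the length of a bounded region have some positive moment, also in the presence of insertions of weight less than $Q$.

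\subsection{A uniform bound}
Let $\Sigma$ be made of pieces $\Sigma_v$ and necks, and let $\V$ be $1$ or $\B$. A \emph{routing} transports the charges of $\V$ along the necks to the pieces, possibly splitting them. It defines a piecewise constant current $j$ in the necks. Let $\mathsf q_v$ be the charge received by $\Sigma_v$ plus its curvature charge $-\frac Q{2\pi}\int_{\Sigma_v}\mc K$. By stability the curvature charge is at least $Q/2$. All the routings that we use therefore have $\mathsf q_v\geq\frac Q2-\frac1\gamma=\frac\gamma4$.

\begin{lemma}\label{lem:bound}
For such routings, uniformly in the plumbing chart and in the boundary cosmological constants,
\[
|\ps\B|\leq C\,\big(1\wedge{\rm dist}(t,s)\big)^\nu\exp\Big(\int_{\rm strips}j^2+\frac12\int_{\rm cylinders}j^2\Big),
\]
where the integrals are taken along the necks. For any one separating strip, of length $T$, the bound holds with an extra factor $T^{-1/2}$. Moreover $\ps1$ and $\ps{B_\gamma(s)}$ are uniformly bounded.
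\end{lemma}

\begin{proof}
Discard the boundary potential. In each piece fix a disk $\mathsf U_v$, and let $\phi_v$ be the average of $\Phi$ on its boundary. Write the area of the concentric disk of half the radius as $e^{\gamma\phi_v}Y_v$. In $\mathsf U_v$, the field $\Phi-\phi_v$ is a Dirichlet free field plus a harmonic function. The covariance of the latter is dominated by that of the harmonic part of the Neumann free field of $\mathsf U_v$. So all negative moments of $Y_v$ are uniformly bounded.

The insertions and the curvature term form the exponential of $\sum\mathsf q_v\phi_v+(\Phi,\rho)$, where $\rho$ is a neutral charge distribution of bounded total variation. By Thomson's principle, the variance of $(\Phi,\rho)$ is at most $2\pi$ times the energy of any flow with divergence $\rho$. Take a flow that is radial within unit distance of each insertion, equal to the uniform current $j$ in the necks, and of bounded energy elsewhere. After renormalization, this shows that $\E e^{(\Phi,\rho)}$ is at most the stated bound.

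Girsanov's theorem shifts the field by the potential of $\rho$. This potential has bounded oscillation on each $\mathsf U_v$. Indeed, by the maximum principle, a dipole placed in $\mathsf U_v$ has a potential of bounded oscillation outside a neighbourhood of $\mathsf U_v$. So the shift changes $\phi_v$ by a constant and $Y_v$ by a bounded factor. For some $\eta,N'>0$,
\begin{equation}\label{eq:pin}
e^{\mathsf q_v\phi_v}\exp\big(-\mu e^{\gamma\phi_v}Y_v\big)\leq Ce^{-\eta|\phi_v|}\big(1+Y_v^{-N'}\big).
\end{equation}
The product of these factors has a bounded integral against $d\mathbf c\otimes\mathbb P$.

If a strip separates the pieces $v$ and $v'$, we may keep a factor $e^{-\eta|\phi_v-\phi_{v'}|/2}$ after integrating over $\mathbf c$. The increment of the cross-sectional mean along the strip is Gaussian with variance $2T$. It is independent of the $Y$'s and of the rest of $\phi_v-\phi_{v'}$. This gives the factor $T^{-1/2}$.

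For $\ps1$ take $j=0$. For $\ps{B_\gamma(s)}$ with $s$ in a neck, declare a unit portion of the neck around $s$ to be a piece. Its charge is $\gamma/2$, and again $j=0$.
\end{proof}

\subsection{A long neck}

\begin{lemma}\label{lem:neck}
Let $\Sigma$ have a single strip of length $T\to\infty$, and let $\hat\Sigma$ converge. Let $\V$ be a product of insertions outside the strip such that $B_\gamma(y_1)B_\gamma(y_2)\V$ satisfies the Seiberg bounds on each component of $\hat\Sigma$. Let $t,s$ have abscissas $T/2+\upsilon\sqrt T+O(1)$ that differ by a fixed $d$. Put $\mathsf s=2\sinh\frac d2$ if they are on the same side, and $\mathsf s=2\cosh\frac d2$ otherwise. Then
\[
\mathsf c_T\,e^{-\eps^2T/4}\ps{\B\V}_\Sigma\to\kk\,e^{-\eps^2\upsilon^2}\,\mathsf s^\nu\,\ps{B_\gamma(y_1)B_\gamma(y_2)\V}_{\hat\Sigma}.
\]
Here $\mathsf c_T=1$ if $\hat\Sigma$ is connected and $\mathsf c_T=\sqrt{4\pi T}$ otherwise. The corresponding laws of the length and area measures converge as well, and no mass remains far from the ends of the strip.

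If instead $t,s$ lie on a shrinking circle at angle $d$, then $e^{-\eps^2T/4}\ps\B_\Sigma\to\kk'(2\sin\frac d2)^\nu\ps{V_\gamma(y)}_{\hat\Sigma}$.
\end{lemma}

\begin{proof}
Let $\phi_1,\phi_2$ be the means of the field on the two ends of the strip, and let $\varphi$ denote the other Fourier modes there. Compare the energies of the harmonic extensions to the strip and to the two caps. This shows that the free law of the field outside the strip has density
\[
N_T^{-1}\,\frac{e^{-(\phi_1-\phi_2)^2/4T}}{\sqrt{4\pi T}}\;k_T(\varphi)
\]
with respect to its law for $\hat\Sigma$. Here $k_T$ is a product of Mehler kernels and tends to $1$ in every $L^q$, $q<\infty$. If $\hat\Sigma$ is connected, the normalization satisfies $N_T\sim(4\pi T)^{-1/2}$. Otherwise $\phi_1-\phi_2$ is distributed according to Lebesgue measure, and $N_T\to1$.

Inside the strip the field is the sum of a Brownian bridge from $\phi_1$ to $\phi_2$, of variance $2$ per unit length, and of an independent lateral part. The lateral covariance between $t$ and $s$ tends to $-2\log(1\mp e^{-d})$. The total charge is $-\eps$. So the conditional expectation of $\B$ is asymptotic to
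\[
e^{-\eps(\phi_1+\phi_2)/2}\;e^{\eps^2T/4-\eps^2\upsilon^2}\;e^{\nu d/2}(1\mp e^{-d})^\nu .
\]

After the Girsanov shift, the bridge seen from either end converges to a Brownian motion with drift $-\eps=\gamma-Q$. The convergence of the field holds in total variation on bounded portions of the strip. A half-infinite strip with this drift and with the weight $e^{(\gamma-Q)\phi_i/2}$ is a cap with $B_\gamma$ at its centre, written in logarithmic coordinates, up to a constant that depends only on the shape of the cap.

With probability close to one, uniformly in $T$, the shifted bridge stays below a constant minus $\eps/2$ times the distance to the nearer end. The lateral masses of unit portions of the strip have a uniformly bounded positive moment. Hence the length and the area at distance more than $M$ from the ends tend to zero in probability as $M\to\infty$, uniformly in $T$. The Seiberg bounds and~\eqref{eq:pin} dominate the integrals over the zero modes, and the claim follows.

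For a shrinking circle the mean is a standard Brownian motion run for time $T/2$, with a free endpoint. The conditional expectation of $\B$ is asymptotic to $e^{-\eps\phi_1}e^{\eps^2T/4}(2\sin\frac d2)^\nu$, and the shift is the drift $\gamma-Q$. The rest of the argument is unchanged.
\end{proof}

\subsection{Second moments near two close points}
Let $\Sigma$ vary in a compact subset of $\mc M_{g,n+1}$, with a metric that is flat near the boundary, and let $r=|t-s|$ be small. Write $\ps\cdot^+$ for correlation functions with $\mu$ replaced by $\mu/2$ and with zero boundary cosmological constants. Decompose $\Sigma\setminus\{t,s\}$ into Whitney cells. For a cell $E$, let $\varrho_t,\varrho_s$ be its distances to $t,s$, and let $\varrho=\varrho_t\wedge\varrho_s$. The diameter of $E$ is comparable to $\varrho$, and there are boundedly many cells at each dyadic scale.

The quantity $\ps{\B\,(L(E)^2+A(E))}^+$ is an integral of correlation functions with an additional insertion. Near the boundary we write this insertion as $B_\gamma(u-\delta)B_\gamma(u+\delta)$ or $V_\gamma(u+i\delta)$.

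\begin{lemma}\label{lem:cell}
One has
\[
\ps{\B\,(L(E)^2+A(E))}^+\leq C\,r^\nu\,\varrho\,\varrho_t^{\,p}\,\varrho_s^{\,p-2}.
\]
If $\varrho\asymp r$, then the range $|\log(\delta/r^2)|>M\sqrt{\log(1/r)}$ contributes a fraction of this bound that tends to $0$ as $M\to\infty$, uniformly in small $r$.
\end{lemma}

\begin{proof}
Suppose first that $\delta<\varrho/20$. Let $\phi_\delta$ be the mean of $\Phi$ on the half-circle of radius $3\delta$ about $u$, plus $Q\log\delta$. Write the area inside this half-circle as $e^{\gamma\phi_\delta}Y$. By scaling, the additional insertion is $\delta^{-2}e^{\gamma\phi_\delta}$ times the normalized exponential of a neutral charge of bounded renormalized energy at scale $\delta$.

Split $e^{\gamma\phi_\delta}=e^{\beta\phi_\delta}e^{2\phi_\delta/\gamma}$. Up to a constant, the second factor is $\delta$ times the regularization of $B_{4/\gamma}(u)$ at scale $3\delta$. As in Lemma~\ref{lem:bound}, fix a disk in the interior of $\Sigma$, with variables $\phi_0$ and $Y_0$. Route to it the curvature charge and the charges of $\B$ and $B_{4/\gamma}$, whose sum is positive.

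Girsanov's theorem produces a Coulomb factor at most $Cr^\nu\varrho_t^p\varrho_s^{p-2}$. Since $\beta>0$, inequality~\eqref{eq:pin} applies to $\phi_\delta$ as well as to $\phi_0$. So the correlation function is at most
\[
C\,r^\nu\varrho_t^p\varrho_s^{p-2}\;\frac1\delta\int_\R\E\Big[e^{-\eta|\phi_\delta|-\eta|\phi_0|}\,(1+Y^{-N'})(1+Y_0^{-N'})\Big]d\mathbf c ,
\]
where the field has been shifted. The neutral charge changes $\phi_\delta,\phi_0,\log Y,\log Y_0$ by bounded amounts, provided $Y$ is restricted to a disk away from the additional insertion.

Condition on the field outside the half-disk of radius $\varrho/2$ about $u$. In the time $\log(1/\delta)$, the variable $\phi_\delta$ is then a Brownian motion of variance $2$ with drift $\frac4\gamma-Q=\eps>0$, and it is independent of $Y$. The conditional negative moments of $Y$ are bounded, uniformly in $\delta$, by an exponential of the oscillation of the harmonic part on the half-disk of radius $\varrho/3$. That oscillation has uniform Gaussian tails.

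A Brownian motion with nonzero drift has a bounded Green function. Hence the integral against $d\delta/\delta$ is bounded, and the integral over $u$ gives the factor $\varrho$. If $\delta\geq\varrho/20$, only one scale is involved. We then replace the half-circle by a circle of radius comparable to $\varrho$ in the cell, and bound $e^{-\eta|\phi_\delta|}$ by $1$.

Finally let $\varrho\asymp r$. Between the scales $1$ and $r$ the shifted mean has drift $\beta_*+\beta+\frac4\gamma-Q=-\eps$. So the Brownian motion above starts at $\phi_0-\eps\log\frac1r+O(\sqrt{\log(1/r)})$, where the error is Gaussian. With probability close to one it visits any fixed neighbourhood of $0$ only when $\log\frac1\delta=2\log\frac1r+O(\sqrt{\log(1/r)})$. The same integrable bound then gives the second assertion.
\end{proof}

\end{document}
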